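# Token sliding is PSPACE-complete at treewidth two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Token Sliding asks whether one independent set of a graph can be turned into another by sliding tokens along edges while keeping the set independent. It is solvable in polynomial time on trees and on block graphs, and it was conjectured to be so on graphs of treewidth two. The smallest treewidth known to be hard was four, where the problem is NP-hard. We prove that Token Sliding is PSPACE-complete at treewidth two, even for graphs of maximum degree three and bounded bandwidth. This determines its complexity for every treewidth bound and refutes the conjecture unless P = PSPACE. We also prove PSPACE-completeness on chordal graphs of bounded bandwidth.

## 1. Introduction

View an independent set of a graph as a set of tokens. A *jump* moves one token to an unoccupied vertex so that the set stays independent. A *slide* is a jump along an edge. Given a graph and two independent sets, **Token Sliding** asks whether they are connected by slides, and **Token Jumping** asks whether they are connected by jumps. Both problems are PSPACE-complete [11, 12, 13].

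### Previous results

Demaine et al. [8] solved Token Sliding on trees in linear time. Francis and Prabhakaran [10] gave a polynomial algorithm for block graphs, in which every block is a clique. There are two natural directions in which to extend these algorithms.

**Small treewidth.** Wrochna [14] proved PSPACE-completeness on graphs of bounded bandwidth. Van der Zanden [15] showed that these graphs may also be taken planar and of maximum degree three. Neither result says how small the treewidth can be. Recently, Abbas, Hamieh, Mouawad and Slim [1] proved that both sliding and jumping are NP-hard at treewidth four. Bousquet conjectured that both are polynomial at treewidth two ([6, Conjecture 68], as reported in [1]).

**Chordal graphs.** Token Sliding is polynomial on interval graphs [5]. It is PSPACE-complete on split graphs [4], and it remains hard when the clique tree has maximum degree three [2]. Both hardness proofs use cliques of unbounded size. On chordal graphs of bounded clique number, it is fixed-parameter tractable in the number of tokens [3].

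### New results

**Theorem 1.** *Token Sliding is PSPACE-complete on graphs of treewidth at most two. This remains true under either of the following restrictions:*

*(a) the graph has maximum degree three and bandwidth less than 420;*

*(b) deleting one vertex makes the graph outerplanar.*

Together with [8], this is a complete classification by treewidth: the problem is solvable in linear time at width one, and is PSPACE-complete for every larger bound. In particular, the sliding part of Bousquet's conjecture is false unless P = PSPACE. Graphs of treewidth two are planar, so (a) also strengthens the sliding result of [15].

The reduction has an unconditional consequence.

**Corollary 2.** *For some ε > 0, each class in Theorem 1 contains arbitrarily large n-vertex yes-instances that require at least $2^{n^{\varepsilon}}$ slides.*

On trees, $O(n^2)$ slides always suffice [8]. A separate and shorter argument handles the chordal direction.

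**Theorem 3.** *Token Sliding is PSPACE-complete on chordal graphs of bandwidth at most some absolute constant. In particular, it is PSPACE-complete on chordal graphs of bounded degree and bounded clique number.*

### Idea of the proof

We treat missing tokens as chips moving in a network. An example of Francis and Prabhakaran [10, Figure 1] shows that arbitrarily many tokens may have to leave a branch of a block graph before one token can reach its end. We adapt this example into a *gate*, which lets a chip pass only if enough other chips are present at a designated end.

We then reduce from Token Jumping on an arbitrary graph to a series-parallel network of gates. The network has $N$ mobile chips, divided between a left side and a right side. Requiring at least $x$ of them on the left and at least $N-x$ on the right tests the division exactly. The division can therefore store a vertex of an arbitrary auxiliary graph. The edges of that graph are encoded in gate thresholds, so they do not raise the treewidth. These edges behave much like the toggles and locks of motion planning [9].

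Section 2 proves hardness for networks. Section 3 turns networks into graphs, and Section 4 bounds the width and degree. Section 5 proves Theorem 3.

## 2. Series-parallel chip networks

A *network* consists of *places* and *gates*. A *distribution* puts a nonnegative number of indistinguishable chips on each place. We often write the name of a place for the number of chips on it.

A gate $\langle p,t,q\rangle$ joins distinct places $p$ and $q$ and has an integer *threshold* $t\ge1$. It allows the following *move*:

> Move one chip from $p$ to $q$, or from $q$ to $p$, provided that $p$ holds at least $t$ chips besides the moving one.

We say that $p$ *controls* the gate. Moves are reversible. We write $c\sim c'$ if the distributions $c$ and $c'$ are connected by moves.

Fix an instance $(H,I,J)$ of Token Jumping, and let $n=|V(H)|\ge1$.

### 2.1 The construction

First we define an auxiliary graph $\Gamma$. Its vertices are called *stations*, and two of them are named $0$ and $1$. Each edge of $\Gamma$ has an *owner* in $V(H)$.

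For $v\in V(H)$, list the neighbours of $v$, and append $v$ itself if the degree of $v$ is even. This gives a list $u_1,\dots,u_d$ of odd length. Add to $\Gamma$ a path
$$0=x_0,\ x_1,\ \dots,\ x_d,\ x_{d+1}=1$$
with new internal stations. We call it the *route* of $v$.

- The edge $x_0x_1$ is the *switch edge* of $v$, and its owner is $v$.
- For $1\le i\le d$, the edge $x_ix_{i+1}$ is a *test edge*, and its owner is $u_i$.

Call $x_i$ *low* if $i$ is even and *high* if $i$ is odd. Number the low stations $0,1,\dots,m-1$, keeping the names $0$ and $1$. Number the high stations $m+1,\dots,N-1$; this defines $N$. We identify stations with their numbers.

We always write an edge as $e=ab$, with low end $a=a_e$ and high end $b=b_e$. Put $j=j_e=b-a\ge2$. Note that $a_e=0$ exactly when $e$ is a switch edge.

The network $\mathcal N$ has two places $L$ and $R$. For every $v\in V(H)$, it has places $A_v,B_v$ and gates
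$$\langle A_v,1,L\rangle,\qquad \langle A_v,1,B_v\rangle,\qquad \langle B_v,1,A_v\rangle .$$

For every edge $e=ab$ of $\Gamma$, with owner $v$, it has five places $P_e,U_e,M_e,W_e,Q_e$. They form the *shuttle* of $e$, and we say that this shuttle is owned by $v$. We omit the subscript $e$ when it is clear. The shuttle has ten gates:

- the *left gate* $\langle B_v,\,a+1,\,P\rangle$;
- the *right gate* $\langle R,\,N-b,\,Q\rangle$;
- the *inner gates* $\langle X,j-1,Y\rangle$ and $\langle Y,1,X\rangle$ for each pair
$$(X,Y)\in\{(P,U),\ (M,U),\ (M,W),\ (Q,W)\}.$$

In the following picture, a double line stands for two parallel gates.

```
L --- A_v === B_v --- P_e === U_e === M_e === W_e === Q_e --- R
```

The shuttles owned by $v$ lie in parallel between $B_v$ and $R$. The resulting branches, one for each $v$, lie in parallel between $L$ and $R$. Thus $\mathcal N$ is series-parallel. Its size and its thresholds are polynomial in $n$.

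For a station $x$ and a set $S\subseteq V(H)$, let $c(x,S)$ be the distribution with

- $x$ chips on $L$ and $N-x$ chips on $R$;
- one chip on $B_v$ for each $v\in S$;
- one chip on $A_v$ for each $v\notin S$.

**Proposition 4.** *The sets $I$ and $J$ are connected by jumps if and only if $c(0,I)\sim c(0,J)$. Moreover, a sequence of $k$ moves yields a sequence of at most $k$ jumps.*

### 2.2 Simulating a jump

For $v\notin S$, let $c_v(x,S)$ be obtained from $c(x,S)$ by putting all chips of $L$ and $A_v$ on $B_v$. Then $c_v(0,S)=c(0,S\cup\{v\})$.

For $x\ge1$ we have $c(x,S)\sim c_v(x,S)$. Indeed, move the $x$ chips of $L$ to $A_v$. Then move $x$ chips to $B_v$ through $\langle A_v,1,B_v\rangle$, and move the last one through $\langle B_v,1,A_v\rangle$.

If $v$ owns $e=ab$, then $c_v(b,S)\sim c_v(a,S)$, by the following moves.

1. Move $j$ chips from $B_v$ to $P$, leaving $a+1$ on $B_v$.
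2. Move one chip to $U$ through $\langle P,j-1,U\rangle$, and the others through $\langle U,1,P\rangle$.
3. Move $j-1$ chips to $M$ through $\langle U,1,M\rangle$, and the last through $\langle M,j-1,U\rangle$.
4. In the same way, move all $j$ chips through $W$ to $Q$.
5. Move them to $R$, which already holds $N-b$ chips.

Consequently:

- $c(a,S)\sim c(b,S)$ if $ab$ is a test edge whose owner is not in $S$;
- $c(0,S\cup\{v\})\sim c(b,S)$ if $0b$ is the switch edge of $v\notin S$.

If $v\notin S$ and $S\cup\{v\}$ is independent, then no edge on the route of $v$ has its owner in $S$. Hence $c(0,S\cup\{v\})\sim c(1,S)$. Two independent sets that differ by a jump have the form $S\cup\{v\}$ and $S\cup\{w\}$, and both of their distributions are connected to $c(1,S)$. This proves the forward implication of Proposition 4.

### 2.3 An invariant

For the converse we must control arbitrary sequences of moves, including those that leave chips in many shuttles at once.

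A *phase* is a station or an edge of $\Gamma$. It determines two numbers $\ell\le h$. For a station $x$, put $\ell=h=x$. For an edge, let $\ell$ and $h$ be its low and high ends.

A phase colours some of the places, and a chip has the colour of its place. The places $L,A_v,B_v$ are always red, and $R$ is always blue. The shuttle of an edge $e=ab$ is of exactly one of the following four kinds. Write $z^+=\max(z,0)$.

| Kind | When | Colours | Requirement |
|---|---|---|---|
| active | the phase is $e$ | none | It holds exactly $j$ chips, and $P=U=0$ or $W=Q=0$. |
| red | $b\le\ell$ | all places red | If $b=\ell$, it holds fewer than $j$ chips and $W=Q=0$. |
| blue | $a\ge h$ | all places blue | If $a=h$, it holds fewer than $j$ chips and $P=U=0$. |
| shut | otherwise | $P$ red, $Q$ blue | $U=M=W=0$, $\ P\le(\ell-a)^+$, $\ Q\le(b-h)^+$. |

Every low station is smaller than every high station. Hence red shuttles occur only when the phase is a high station, and blue shuttles only when it is a low station. When the phase is an edge, all shuttles except the active one are shut. A shut shuttle has $\ell<b$ and $a<h$, so its requirement implies $P,Q<j$.

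A distribution *fits* a phase if

- $A_v+B_v\ge1$ for all $v$;
- there are exactly $n+\ell$ red chips and exactly $N-h$ blue chips;
- every shuttle meets its requirement.

Let $\rho$ and $\beta$ be the total numbers of red and blue chips inside shuttles. The first two conditions alone imply
$$A_v+B_v+\rho\le\ell+1\quad\text{for every }v,\qquad\qquad R+\beta=N-h. \tag{1}$$
The inequality holds because each of the other $n-1$ pairs $A_u,B_u$ holds a red chip.

Given a distribution and a phase that it fits, call $v$ *marked* if $A_v=0$, $B_v=1$, and no shuttle owned by $v$ holds a red chip.

**Lemma 5.** *Suppose that $c$ fits a phase $\varphi$, and that $c'$ is obtained from $c$ by one move. Then $c'$ fits a phase $\varphi'$ for which one of the following holds.*

*(i) $\varphi'=\varphi$, and the marked set is unchanged.*

*(ii) $\{\varphi,\varphi'\}=\{e,a_e\}$ for an edge $e$, and the marked set is unchanged.*

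*(iii) $\{\varphi,\varphi'\}=\{e,b_e\}$ for an edge $e$. The owner of $e$ is unmarked in phase $b_e$, and it is marked in phase $e$ if and only if $a_e=0$. No other vertex changes status.*

*Proof.* Every gate leading out of $\{A_v,B_v\}$ is controlled by $A_v$ or $B_v$. Hence $A_v+B_v\ge1$ is preserved. A move among $L,A_v,B_v$ clearly preserves fitting $\varphi$. Every other move uses a gate of the shuttle of some edge $e=ab$. Let $v$ be its owner.

**Inner gates.** None can be used in a shut shuttle, since $P,Q<j$ and $U=M=W=0$.

If $W=Q=0$, then the only inner move that puts a chip on $W$ or $Q$ uses $\langle M,j-1,W\rangle$, and it needs $M\ge j$. This is impossible in a red shuttle with $b=\ell$. In the active shuttle it leaves $P=U=0$. The symmetric statements hold when $P=U=0$. Thus inner moves preserve fitting $\varphi$.

**The left gate.** A chip can enter the shuttle only if $B_v\ge a+2$. A chip can leave only if $B_v\ge a+1$ and $P\ge1$.

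*Suppose the shuttle is blue.* Then $\ell=h\le a$. By (1), no chip can enter. A chip can leave only if $a=\ell=h$, but then $P=0$. So the gate cannot be used.

*Suppose the shuttle is shut or red.* The move is between red places, so (1) holds afterwards. A leaving chip violates no requirement. After a chip enters, we have $B_v\ge a+1$, and (1) gives $\rho\le\ell-a$. Therefore $c'$ fits $\varphi$, unless $b=\ell$ and the shuttle now holds exactly $j$ chips.

In that exceptional case $\varphi=b$. By (1), we have $A_v=0$ and $B_v=a+1$, and no other shuttle holds a red chip. Then $c'$ fits the phase $e$, for the following reasons.

- The shuttle of $e$ holds $j$ chips and has $W=Q=0$.
- The red total drops from $n+b$ to $n+a$. The blue total and $h$ are unchanged.
- The other formerly red shuttles are empty.
- The formerly shut shuttles have $P=0$ and keep their bounds on $Q$.

*Suppose the shuttle is active.* Then $\ell=a$, so no chip can enter. If a chip leaves, then by (1) we had $A_v=0$, $B_v=a+1$ and $\rho=0$. We also had $P\ge1$, and hence $W=Q=0$. Then $c'$ fits the phase $b$, for the following reasons.

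- The shuttle of $e$ becomes red, holds $j-1$ chips, and has $W=Q=0$.
- The red total rises to $n+b$. The blue total and $h$ are unchanged.
- The shuttle of any other edge $e'$ has chips only on $Q_{e'}$, and it has at most $(b_{e'}-b)^+$ of them. If it becomes red, it is therefore empty. Otherwise it stays shut and meets its requirement.

In both phase changes, no shuttle other than that of $e$ holds a red chip, before or after the move. In phase $e$ we have $A_v=0$ and $B_v=a+1$, and the shuttle of $e$ is uncoloured. In phase $b$ we have $B_v=a+2$. This gives (iii).

**The right gate.** The analysis of fitting is the mirror image. Exchange red with blue and $P,U$ with $Q,W$, and replace $B_v-1,\ \ell,\ a,\ \rho$ by $R,\ N-h,\ N-b,\ \beta$.

Thus the right gate of a red shuttle cannot be used, and after a chip enters a shut or blue shuttle we have $\beta\le b-h$. The phase changes in just two cases. It changes from $a$ to $e$ when the $j$-th chip enters, and from $e$ to $a$ when a chip leaves. In both cases no other shuttle holds a blue chip, and the shuttles that change between blue and shut are empty. No red chip moves, and no chip gains or loses the colour red. This gives (ii).

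**Marks when the phase is unchanged.** We have seen that such a move is either inside the active shuttle or between places of the same colour. It can affect the status of a vertex $u$ only if it moves a red chip through one of the following gates.

- *A gate controlled by $A_u$.* Then $A_u\ge1$ before and after the move.
- *A gate controlled by $B_u$.* Then $B_u$ holds a stationary chip. Both before and after, the moving chip is on $A_u$, on $B_u$, or in a shuttle owned by $u$.
- *An inner gate of a shuttle owned by $u$.* Then that shuttle holds a red chip before and after.

In each case $u$ is unmarked both before and after the move. This gives (i). ∎

### 2.4 Recovering the jumps

Consider a sequence of moves from $c(0,I)$ to $c(0,J)$. The first distribution fits phase $0$ with marked set $I$. Lemma 5 assigns a phase and a marked set to each later distribution. At the end $R=N$, so $h=0$ by (1). The final phase is therefore $0$, and the final marked set is $J$.

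Let $\Gamma^*$ be $\Gamma$ with every edge subdivided once, so that its vertices are the phases. Ignoring steps in which the phase stays the same, the phases form a closed walk in $\Gamma^*$ starting at $0$.

If $e$ is the switch edge of $v$, call the edge $\{e,b_e\}$ of $\Gamma^*$ the *door* of $v$. Deleting all doors leaves two components. The *near part* is a star centred at $0$. The *far part* is a tree formed by paths that meet at station $1$, one path for each vertex of $H$. By Lemma 5, the marked set obeys the following rules.

- Crossing the door of $v$ into the far part changes $v$ from marked to unmarked. Crossing it in the other direction changes $v$ from unmarked to marked.
- No other change of marks occurs.
- For a test edge $e$, the walk can traverse $\{e,b_e\}$ only while the owner of $e$ is unmarked.

Consider one visit to the far part. Suppose that the marked set just before the visit is an independent set $I'$. Say the walk enters through the door of $v$ and returns through the door of $w$. Then $v\in I'$, and the marked set is $S=I'\setminus\{v\}$ throughout the visit. Afterwards it is $S\cup\{w\}$, where $w\notin S$.

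If $w=v$, nothing has changed. If $w\ne v$, the walk has traversed the entire path of $w$ in the far part. It has therefore passed every test edge on the route of $w$, so no neighbour of $w$ lies in $S$. Thus $S\cup\{w\}$ is independent and is obtained from $I'$ by a jump.

By induction on the visits, $I$ and $J$ are connected by jumps, with at most one jump per visit. This completes the proof of Proposition 4. ∎

## 3. Simulating networks by sliding tokens

### 3.1 Two cells

We use two small graphs, called *cells*. Each has distinguished vertices called *ports*.

- The **spider** has a centre adjacent to three ports, and each port has its own pendant leaf. All three ports are *ordinary*.
- The **valve** consists of a triangle $o,w,y$ and a path $y,y',g,f$. It has an *ordinary* port $o$ and a *guarded* port $g$.

```
      w
     / \
    o---y---y'---g---f
```

Both cells have the following properties.

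**(C1)** For each $k\le3$, all independent $k$-sets are connected by slides inside the cell.

**(C2)** Some independent 3-set contains no port.

**(C3)** The largest independent set containing a given port has size 3 if the port is ordinary, and size 2 if it is guarded.

For the spider, (C2) and (C3) are immediate. If there are at most three tokens, a token on the centre can slide into an empty leg. All tokens can then slide to leaves. While the others rest on leaves, any token can travel to an empty leaf. This proves (C1).

For the valve, the only independent sets of size at least three are $\{w,y',f\}$ and $\{o,y',f\}$, and they differ by a slide. The set $\{w,g\}$ is independent. This proves (C2), (C3), and the case $k=3$ of (C1).

An independent 2-set of the valve is either $\{y',f\}$, in which case we slide $y'$ to $y$, or it has one token in the triangle and one in $\{y',g,f\}$. From there, slide the triangle token to $w$ and the other token to $f$. The cases $k\le1$ are trivial.

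Now let $K$ be a simple graph. Form a graph $G$ by replacing each node of $K$ with a cell, and each edge of $K$ with a *link*, that is, an edge between a port of one cell and a port of the other. A port may lie on several links.

A cell with $k\le3$ tokens has $3-k$ *holes*. A *transfer* moves one hole across a link, keeping all hole counts in $\{0,1,2,3\}$, subject to one rule:

> If the link uses the guarded port of a valve, then that valve has at least one hole both before and after the transfer.

An independent set of $G$ is *parked* if it has at most three tokens in each cell and none on a port.

**Lemma 6.**

*(a) If every cell has at most three tokens, this remains true after a slide. The slide either preserves all hole counts or performs a transfer.*

*(b) Two parked sets whose hole counts are connected by transfers are connected by slides.*

*Proof.* A token enters or leaves a cell only at a port, so (a) follows from (C3).

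For (b), parked sets with equal hole counts are connected by (C1), applied to one cell at a time. It remains to realize a single transfer. Suppose that it sends a token from port $p$ of a cell $X$ to port $q$ of a cell $Y$. Let these cells hold $k$ and $k'$ tokens.

By (C3) and the rule for transfers, $X$ has an independent $k$-set $Z_X$ containing $p$, and $Y$ has an independent $(k'+1)$-set $Z_Y$ containing $q$. Rearrange $Y$ to $Z_Y\setminus\{q\}$, and then rearrange $X$ to $Z_X$. Slide from $p$ to $q$. Finally, use (C1) and (C2) to park $Y$ and then $X$.

All other cells stay parked. The only link between $X$ and $Y$ is $pq$, and whenever we rearrange one of these cells, the end of $pq$ in the other cell is vacant. So all these slides are legal. ∎

### 3.2 Gates as chains of valves

Fix a network and a total number $C\ge1$ of chips. A *skeleton* of the network is a graph $K$ consisting of exactly the following parts.

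- For each place $p$, there is a connected graph $K_p$ with at least $C$ nodes. These graphs are disjoint, and their nodes become spiders.
- For each gate $\langle p,t,q\rangle$, there is a path from a node of $K_p$ to a node of $K_q$ through $t$ new nodes $T_1,\dots,T_t$. These nodes become valves. Each valve uses its ordinary port for the link towards $K_p$, and its guarded port for the link towards $K_q$.

Links may use any ports of the spiders. Let $G$ be the resulting graph. An *encoding* of a distribution $c$ of $C$ chips is a parked set with $c(p)$ holes in $K_p$ for every $p$, and no holes in valves. Encodings exist by (C2).

**Proposition 7.** *Encodings of $c$ and $c'$ are connected by slides if and only if $c\sim c'$. Moreover, a sequence of $k$ slides yields a sequence of at most $k$ moves.*

*Proof.* By Lemma 6, we may work with transfers.

**From moves to transfers.** Holes can be redistributed arbitrarily inside $K_p$. To see this, take a path from a cell that has a hole to a cell that has room for one, and induct on its length. If the second cell has room, transfer a hole to it and continue from there. Otherwise, first send one of its holes to the end of the path, and then replace that hole from the first cell.

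By reversibility, it suffices to simulate a move from $p$ to $q$ through $\langle p,t,q\rangle$. In this case $K_p$ has at least $t+1$ holes. For $i=1,\dots,t$ in turn, send a hole from $K_p$ to $T_i$. This is allowed because each of $T_1,\dots,T_{i-1}$ already has a hole. Send one more hole through all the valves into $K_q$. Then bring the holes of $T_t,\dots,T_1$ back to $K_p$, in that order. Redistribution inside $K_p$ and $K_q$ supplies a hole, or room for one, at the ends of the path whenever needed.

**From transfers to moves.** We associate a distribution with every assignment of hole counts. Consider a gate $\gamma=\langle p,t,q\rangle$ whose valves have $d_1,\dots,d_t$ holes. Put $s_{t+1}=0$ and
$$s_i=\sum_{r=i}^{t}(d_r-1)\quad(1\le i\le t).$$
Define
$$\operatorname{out}(\gamma)=\max_{1\le i\le t+1}s_i,\qquad \operatorname{in}(\gamma)=\sum_{r=1}^{t}d_r-\operatorname{out}(\gamma).$$
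Both numbers are nonnegative. Credit $\operatorname{in}(\gamma)$ to $p$ and $\operatorname{out}(\gamma)$ to $q$.

For each place $p$, let $\hat c(p)$ be the number of holes in $K_p$ plus all credits to $p$. For an encoding of $c$ we have $\hat c=c$. We claim that every transfer either preserves $\hat c$ or changes it by one legal move.

1. *A transfer inside some $K_p$* does not change $\hat c$.

2. *A transfer between $T_i$ and $T_{i+1}$* changes only $s_{i+1}$ among the sums. Both before and after, $d_i\ge1$, and hence $s_i\ge s_{i+1}$. So the maximum is unchanged, and so are both credits.

3. *A transfer between $T_t$ and $K_q$* has $d_t\ge1$ before and after. Thus $s_t\ge s_{t+1}$, and the maximum is attained among $s_1,\dots,s_t$. These sums all change by the same amount as $d_t$. So $\operatorname{in}(\gamma)$ is unchanged, and the change in $\operatorname{out}(\gamma)$ cancels the change in $K_q$.

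4. *A transfer from $K_p$ to $T_1$* increases $s_1$ by one and changes no other sum. If $\operatorname{out}(\gamma)$ is unchanged, then $\operatorname{in}(\gamma)$ increases by one and $\hat c$ is unchanged. Otherwise $\operatorname{out}(\gamma)$ increases by one and now equals $s_1$, so that $\operatorname{in}(\gamma)=t$. Then one chip of $\hat c$ moves from $p$ to $q$, and at least $t$ remain on $p$. This is a legal move.

A transfer from $T_1$ to $K_p$ is the reverse of the last case. ∎

## 4. Proofs of Theorem 1 and Corollary 2

Token Sliding belongs to PSPACE, and Token Jumping is PSPACE-hard [12, 13]. By Propositions 4 and 7, it suffices to construct in polynomial time a skeleton $K$ of $\mathcal N$, with $C=N+n$, whose graph $G$ has the required structure.

In each spider we will use either a different port for every link, or the same port for all links. In both cases $G$ is obtained from $K$ by

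- subdividing edges;
- attaching pendant trees;
- adding, for each valve, the vertex $w$ adjacent to both ends of the edge $oy$.

Here a spider node of $K$ corresponds to the centre of the spider in the first case, and to the common port in the second. These operations preserve treewidth at most two. So $G$ has treewidth at most two whenever $K$ does.

**Proof of (a).** A *layering* assigns nodes to layers $0,1,2,\dots$ so that adjacent nodes lie in equal or consecutive layers. Its *width* is the largest size of a layer.

We follow the series-parallel construction of $\mathcal N$. For each two-terminal subnetwork, we build a skeleton $K$ of maximum degree at most three, with a layering and two nodes $s,s'$. These nodes belong to the two terminal places, have degree one, and lie in layer $0$. We also ensure that $K+ss'$ has treewidth at most two. We use the standard fact that gluing two graphs along an edge preserves treewidth at most two.

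*A single gate of threshold $t$.* Take a path of $C$ spider nodes, $t$ valve nodes and $C$ spider nodes, with ends $s,s'$. Folding the path in half gives a layering of width 2. The graph $K+ss'$ is a cycle.

*Series composition.* Given $(K_1,s_1,s_1')$ and $(K_2,s_2,s_2')$, add the edge $s_1's_2$, and put $s=s_1$ and $s'=s_2'$. Keep every node in its layer. The width is at most the sum of the two widths. The graph $K+ss'$ is a subgraph of the graph obtained by gluing each $K_i+s_is_i'$ to the 4-cycle $s_1s_1's_2s_2'$.

*Parallel composition.* Given any number of triples $(K_i,s_i,s_i')$, shift their layerings so that they occupy disjoint consecutive ranges, starting at layer 1. Add two paths of spider nodes, one for each terminal place. Each path has one node in every layer, including layer 0. Their nodes in layer 0 are $s$ and $s'$. Join $s_i$ to the node of the first path in its layer, and join $s_i'$ to the node of the second path in that layer.

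All degrees remain at most three, and the width is at most two more than the largest previous width. The two paths form a subgraph of a ladder with end rung $ss'$. Each $K_i+s_is_i'$ is attached to a rung through a 4-cycle. Hence $K+ss'$ has treewidth at most two.

The resulting widths are bounded as follows.

| Subnetwork | Width |
|---|---|
| one gate | 2 |
| two parallel gates | 4 |
| a shuttle with its left and right gates | $2+4\cdot4+2=20$ |
| all shuttles owned by $v$ | 22 |
| the branch of $v$ | $2+4+22=28$ |
| the whole network | 30 |

A parallel composition increases the total number of nodes by at most a constant factor, and parallel compositions are nested to depth three. Thus $K$ has polynomial size.

Use a different port for every link. Then $G$ has maximum degree three. A cell has at most seven vertices, so $G$ has a layering of width at most 210. Listing its vertices layer by layer gives bandwidth less than 420. ∎

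**Proof of (b).** Let every $K_p$ be a star with $C$ nodes, and attach all gate paths to the centres of the stars. Then $K$ is a subdivision of $\mathcal N$ with pendant nodes, so it has treewidth at most two. In each spider use a single port for all links. Let $r$ be this port in the central spider of $K_R$.

The network $\mathcal N-R$ is a tree with some edges doubled. Hence every block of $G-r$ with more than two vertices is a cycle, possibly with triangles attached along distinct edges. All such blocks are outerplanar, so $G-r$ is outerplanar. ∎

**Proof of Corollary 2.** For every $k$ there is a Token Jumping yes-instance on $10k$ vertices whose shortest solution has $5(3^k-1)$ jumps [7]. Our reduction produces a yes-instance with $k^{O(1)}$ vertices. By Propositions 4 and 7, it requires at least that many slides. ∎

## 5. Chordal graphs: proof of Theorem 3

We use the following theorem of Wrochna [14]. There are a fixed finite alphabet and a fixed set of allowed ordered pairs of letters for which the next problem is PSPACE-complete. Call a word *valid* if every pair of consecutive letters is allowed. Given two valid words of equal length, decide whether they are connected by single-letter changes through valid words.

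Let the words have length $m$. Pad them with a fixed end marker at positions $0$ and $m+1$.

### The construction

A *rule at position $i$*, where $1\le i\le m$, replaces a valid triple $rst$ at positions $i-1,i,i+1$ by another valid triple $rs't$. There are $O(1)$ rules at each position.

Create a *letter seat* $(i,s)$ for each position $i$ and each letter $s$ that may occur there. For each rule, create six *private seats* $z_4,\dots,z_9$. Define its *inputs* and *outputs*, respectively, by
$$(z_1,z_2,z_3)=\big((i-1,r),(i,s),(i+1,t)\big),$$
$$(z_{10},z_{11},z_{12})=\big((i-1,r),(i,s'),(i+1,t)\big).$$
The nine sets $\{z_k,z_{k+1},z_{k+2},z_{k+3}\}$, for $1\le k\le9$, are the *windows* of the rule. We call the first three *input windows* and the last three *output windows*. The middle three contain only private seats.

The vertices of the graph $G$ are the seats and the windows. Each window is adjacent to its four seats. Two distinct windows are adjacent if the positions of their rules differ by at most two. There are no other edges.

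The windows induce an interval graph. Windows sharing a seat are adjacent, so every seat is simplicial. Hence $G$ is chordal. There are $O(1)$ vertices per position, and ordering them by position gives bounded bandwidth.

Encode a word $w$ by leaving the seats $(i,w_i)$ vacant and putting tokens on all other seats.

### A game on the seats

In the *seat game*, tokens occupy only seats. A step chooses a window containing exactly one token and moves that token to another seat of the window. Each step can be performed in $G$ by two slides through the window vertex.

An applicable rule is carried out by moving the token on $z_{k+3}$ to $z_k$, for $k=1,\dots,9$ in order. Thus connected words have encodings that are connected by slides.

For the converse, say that a state of the seat game *represents* a valid word $w$ if positions can be assigned to rules so that the following conditions hold.

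1. Each position $p$ is either *free* or *held*. If it is free, its only vacant letter seat is $(p,w_p)$. If it is held, it has no vacant letter seat, and it is assigned to exactly one rule whose triple of positions contains $p$.
2. A rule holding $k$ positions has exactly $k$ vacant private seats.
3. A rule holding $k\ge1$ positions satisfies at least one of the following.
   - **(F)** The word $w$ agrees with its inputs at those positions. If $k<3$, its vacant private seats lie in $\{z_4,z_5,z_6\}$.
   - **(B)** The word $w$ agrees with its outputs at those positions. If $k<3$, its vacant private seats lie in $\{z_7,z_8,z_9\}$.

The encoding of $w$ represents $w$ and no other word.

**Lemma 8.** *In a state representing $w$, every window contains a token. After one step, the state represents $w$ or a valid word differing from $w$ in one letter.*

*Proof.* Let $Z$ be a window of a rule that holds $k$ positions. Then $Z$ contains at most $k$ vacant private seats and at most $3-k$ vacant letter seats. So it contains a token.

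Suppose that a step uses $Z$. Then both bounds are attained. Thus $Z$ contains all vacant private seats of the rule. Moreover, the other $3-k$ positions of the rule are free, and their vacant seats lie in $Z$. If $Z$ contains only private seats, then $k=3$ and the step preserves all conditions.

Otherwise, by symmetry, assume that $Z$ is an input window. We first arrange that $w$ agrees with all three inputs.

- If $k=0$, this already holds.
- If $0<k<3$, the vacant private seats lie in $\{z_4,z_5,z_6\}$, so (F) holds. The free positions agree with the inputs because their vacant seats lie in $Z$.
- If $k=3$, then $w$ agrees with all inputs or with all outputs. In the latter case, change its letter $s'$ at position $i$ to $s$. The new word is valid. The state represents it, because this rule holds position $i$.

After the step, let the rule hold exactly those of its three positions that have no vacant letter seat. The window still has three vacant seats, so Conditions 1 and 2 hold. If the rule holds a position, it satisfies (F). No other rule is affected. ∎

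### From slides to the game

Consider a sequence of slides starting at the encoding of a word. Let the *home* of a token be the seat it occupied most recently. We show by induction that the homes form a state reached in the seat game, and that a token on a window vertex has its home in that window.

The seats of an occupied window vertex are unoccupied. Two occupied window vertices are nonadjacent, so they have no common seat. Hence an occupied window contains the home of no other token. There are three kinds of slide.

- A slide from a seat to a window changes no home.
- A slide from a window to a seat either changes no home or is a step of the game.
- Suppose that a token slides from a window to another window $Z'$. No home changes. The new set is independent, so no other token has its home in $Z'$. By Lemma 8, some home lies in $Z'$. It must be the home of the moving token.

This completes the induction. If the encodings of two words are connected by slides, they are therefore connected in the seat game. By Lemma 8, the words are then connected by valid single-letter changes. This proves Theorem 3. ∎

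## 6. What remains open

The independent sets in Theorem 1 are not maximum, and the proof relies on holes having to travel along edges. It therefore does not settle the Token Jumping part of Bousquet's conjecture. For Token Sliding, the main remaining class inside treewidth two is that of outerplanar graphs. By Theorem 1(b), adding a single vertex to that class already gives PSPACE-completeness. We also do not know the smallest clique number for which the problem is hard on chordal graphs.

## References

1. H. Abbas, H. Hamieh, A. E. Mouawad, A. Slim. Independent set reconfiguration is hard at treewidth four. arXiv:2611.20205, 2026.
2. R. Adak, S. G. Nanoti, P. Tale. Revisiting token sliding on chordal graphs. arXiv:2502.12749, 2025.
3. V. Bartier, N. Bousquet, A. E. Mouawad. Galactic token sliding. ESA 2022; arXiv:2204.05549.
4. R. Belmonte, E. J. Kim, M. Lampis, V. Mitsou, Y. Otachi, F. Sikora. Token sliding on split graphs. *Theory Comput. Syst.* 65, 2021.
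5. M. Bonamy, N. Bousquet. Token sliding on chordal graphs. WG 2017, LNCS 10520, 127–139.
6. N. Bousquet. *A Journey on Configuration Graphs: Coloring and Independent Set Reconfiguration.* Habilitation thesis, 2024.
7. Core Challenge 2022: Solver and graph descriptions. arXiv:2208.02495, 2022.
8. E. D. Demaine, M. L. Demaine, E. Fox-Epstein, D. A. Hoang, T. Ito, H. Ono, Y. Otachi, R. Uehara, T. Yamada. Linear-time algorithm for sliding tokens on trees. *Theoret. Comput. Sci.* 600, 2015.
9. E. D. Demaine, I. Grosof, J. Lynch, M. Rudoy. Computational complexity of motion planning of a robot through simple gadgets. FUN 2018.
10. M. C. Francis, V. Prabhakaran. Token sliding independent set reconfiguration on block graphs. arXiv:2410.07060, 2024.
11. R. A. Hearn, E. D. Demaine. PSPACE-completeness of sliding-block puzzles and other problems through the nondeterministic constraint logic model of computation. *Theoret. Comput. Sci.* 343, 2005.
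12. T. Ito, E. D. Demaine, N. J. A. Harvey, C. H. Papadimitriou, M. Sideri, R. Uehara, Y. Uno. On the complexity of reconfiguration problems. *Theoret. Comput. Sci.* 412, 2011.
13. M. Kamiński, P. Medvedev, M. Milanič. Complexity of independent set reconfigurability problems. *Theoret. Comput. Sci.* 439, 2012.
14. M. Wrochna. Reconfiguration in bounded bandwidth and tree-depth. *J. Comput. Syst. Sci.* 93, 2018; arXiv:1405.0847.
15. T. C. van der Zanden. Parameterized complexity of graph constraint logic. IPEC 2015; arXiv:1509.02683.
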